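\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.4cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\bH}{\overline{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\numberwithin{equation}{section}

\begin{document}

\title[Stability for finite index subgroups]{Rational homological stability for all finite index subgroups of automorphism groups of free groups}
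\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_n$ be the free group of rank $n$. We prove that there is a constant $C_0$ such that, for $j\ge1$ and $n\ge C_0j$, the $j$th homology and cohomology of $\Aut(F_n)$ vanish with coefficients in every unitary representation. The same holds for $\Out(F_n)$ and for the groups $F_n^r\rtimes\Aut(F_n)$. In particular, all finite index subgroups of these groups have trivial rational homology in a range of dimensions that grows linearly with $n$ and does not depend on the subgroup. This answers a question of Bader and Sauer, with a bound of the best possible order.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Aut(F_n)$ and $\Out(F_n)$ be the groups of automorphisms and outer automorphisms of the free group $F_n$. Following Bader and Sauer, a group $\Gamma$ has \emph{property $[T_k]$} if $H^j(\Gamma;E)=0$ for every unitary representation $E$ and all $1\le j\le k$. For $k=1$ this is Kazhdan's property (T). By Shapiro's lemma, $[T_k]$ forces every finite index subgroup of $\Gamma$ to have trivial rational homology in dimensions $1,\dots,k$.

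We prove that $\Aut(F_n)$ has $[T_k]$ as soon as $n$ exceeds a fixed multiple of $k$. In \cite{BS25} it is asked whether there is an (explicit) $n_k$ such that $\Aut(F_n)$ has $[T_k]$ for $n\ge n_k$. Our result shows that $n_k$ exists and is linear in $k$.

\medskip

Here is what was known. The homology of $\Aut(F_n)$ stabilizes in a linear range \cite{HV98,HV04}, and the stable rational homology is trivial \cite{Gal11}. Linear stable ranges are also known for automorphism groups with boundaries \cite{HW05}, and rationally for the groups lying between the pure and the full partially symmetric automorphism groups \cite{Zar12}. These arguments use the transitivity of a specific group on the simplices of a complex, or the shape of a specific quotient, and so do not apply to an arbitrary finite index subgroup. For such subgroups the known case is dimension one, where $\Aut(F_n)$ has property (T) for $n\ge4$ \cite{KNO19,KKN21,Nit22}; see \cite{Nit23,FSS26} for other proofs in large rank. In contrast, Borel's stability theorem \cite{Bor74} applies to all finite index subgroups of $\mathrm{SL}_n(\mathbb Z)$ at once, and it was extended to unitary coefficients in \cite{BS23}. Both of these proofs use the ambient Lie group. Our main result is the analogous statement for free groups.

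\begin{theorem}[Vanishing in a linear range]\label{main}
There is a constant $C_0$ with the following property. Let $\Gamma$ be $\Aut(F_n)$, $\Out(F_n)$, or $F_n^r\rtimes\Aut(F_n)$ for any $r$, and let $E$ be a unitary representation of $\Gamma$. If $j\ge1$ and $n\ge C_0j$, then
$$H_j(\Gamma;E)=0\quad\text{and}\quad H^j(\Gamma;E)=0.$$
\end{theorem}

\begin{corollary*}
Every finite index subgroup of one of these groups has trivial rational homology in dimensions $1\le j\le n/C_0$.\qed
\end{corollary*}

No range that grows faster than linearly is possible. Indeed $\Aut(F_n)$ is residually finite, has virtual cohomological dimension $2n-2$, and has non-zero rational Euler characteristic \cite{BV20}. Hence some finite index subgroup has non-trivial rational homology in a positive dimension at most $2n-2$.

The proof also handles twisted coefficients. For trivial $E$, stable vanishing in the next theorem is due to Djament and Vespa \cite{DV15}.

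\begin{theorem}[Twisted coefficients]\label{twisted}
Let $H=H_1(F_n;\C)$ and let $E$ be a unitary representation of $\Aut(F_n)$. If $s\ge1$, $j\ge0$ and $n\ge C_0(j+s)$, then $H_j(\Aut(F_n);H^{\otimes s}\otimes E)=0$.
\end{theorem}

The inputs are the estimate for Kazhdan constants in \cite{KKN21}, the theorem of Galatius, and the connectivity of sphere complexes. The idea is as follows. By induction on $j$, a homology class is supported away from a bounded set $Y$ of generators. If its coefficients are moved by multiplying elements of $Y$ by the other generators, the class dies. If not, inserting elements of $Y$ along spheres resolves the coefficients by representations of sphere stabilizers, and the class dies again. The difficulty is that a bounded $Y$ only provides boundedly many steps of either argument. We get around this by inducting over complexes of coefficients, in such a way that each time $Y$ grows the complex becomes more highly connected.

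In Section~\ref{sec:spheres} we recall the sphere complexes and fix notation. In Section~\ref{sec:angles} we estimate angles between spaces of fixed vectors. In Section~\ref{sec:stab} we deduce our results from the Acyclicity Theorem, Theorem~\ref{acyclic}, which is proved in Section~\ref{sec:conn}.

\section{Sphere systems and our groups of interest}\label{sec:spheres}

For a finite set $S$ of letters, let $F_S$ be the free group on $S$, let $G_S=\Aut(F_S)$, let $W_S\le G_S$ be the group of signed permutations, and put $\Gamma_S^r=F_S^r\rtimes G_S$. For $S\subseteq T$ we regard $\Gamma^r_S$ as a subgroup of $\Gamma^r_T$. We write $S+x$ and $S-x$ for adding and removing a letter. When describing an automorphism we omit the letters that it fixes.

Let $B$ and $Y$ be disjoint. For $y\in Y$ and $a\in F_B$ let $t_y^a$ be the automorphism $y\mapsto ya$, and let
$$A_Y(B)=\langle G_Y,\ t_y^a \mid y\in Y,\ a\in F_B\rangle\le G_{Y\cup B}.$$
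This group is normalized by $G_B$, and it commutes with $A_{Y'}(B)$ if $Y'$ is disjoint from $Y$. Replacing the letter $z$ by $zy^{-1}$ shows that
\begin{equation}\label{conj}
t_y^at_z^a\text{ is conjugate to }t_y^a\text{ by an element of }G_Y\qquad(y\ne z).
\end{equation}

\noindent\textbf{Spheres:} Let $M_{n,s}$ be the connected sum of $n$ copies of $S^1\times S^2$ with $s\ge1$ open balls removed. We call $n$ its \emph{genus}, and choose one boundary sphere as the \emph{base sphere}. Its mapping class group modulo twists along spheres is $F_n^{s-1}\rtimes\Aut(F_n)$. A \emph{system} is a set of isotopy classes of disjoint spheres, none bounding a ball or parallel to the boundary. It is \emph{coconnected} if its complement is connected, and \emph{simple} if all components of its complement are simply connected. Write $M_S=M_{|S|,1}$, with fundamental group $F_S$, and let $\ell_x$ be the sphere dual to $x\in S$. We use the following facts from \cite{Hat95} and \cite{HV04}.
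\begin{itemize}
\item[(S1)] $G_S$ is transitive on coconnected systems in $M_S$ of a given size. For $I\subseteq S$, the stabilizer of $\{\ell_x\}_{x\in I}$ is $\St_I\rtimes W_I$. Here $\St_I\cong\Gamma^{2|I|}_{S\setminus I}$ consists of the automorphisms that preserve $F_{S\setminus I}$ and multiply each $x\in I$ on both sides by elements of $F_{S\setminus I}$.
\item[(S2)] The poset of simple systems in $M_{n,s}$ is contractible. (For $n=0$ it contains the empty system.) Applying this to each complementary component, the poset of simple systems containing a given system is contractible.
\item[(S3)] A \emph{handle system} is a coconnected system together with an \emph{enveloping sphere}. The latter cuts off a region that contains the system and the base sphere, but no other boundary sphere, and that becomes a punctured ball when cut along the system. Handle systems are the simplices of an $(n-3)/2$-connected complex. So its augmented chain complex, graded by the number of handles, is exact in degrees $<n/2$. The link of a simplex is the complex of handle systems beyond its enveloping sphere. The group $\Gamma^r_S$ is transitive on handle systems of a given size, and the one corresponding to $J\subseteq S$ has stabilizer $\Gamma^r_{S\setminus J}\times W_J$.
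\end{itemize}

\noindent\textbf{Bottom rows:} Unitary homology need not vanish in dimension zero, and we build this exception into the notation. A \emph{bottom row} for a $\C\Gamma$-module $M$ is a vector space $U(M)$ with a $\Gamma$-invariant linear map $M\to U(M)$. Maps, homotopies and exact sequences of such modules are required to be maps, homotopies and exact sequences on bottom rows as well. For a non-negatively graded complex $K$ of such modules, let $\bH_*(\Gamma;K)$ be the homology of the mapping fiber of $C_*(\Gamma;K)\to U(K)$. Thus there is an exact sequence
\begin{equation}\label{les}
H_{d+1}(U(K))\to\bH_d(\Gamma;K)\to H_d(\Gamma;K)\to H_d(U(K)).
\end{equation}
Short exact sequences give long exact sequences in $\bH$. An induced module inherits its bottom row, and Shapiro's lemma holds. Passing to a finite extension of $\Gamma$ amounts to taking coinvariants everywhere.

A unitary representation $E$ always has bottom row $E^\Gamma$, via the orthogonal projection $p_\Gamma$. If $\Gamma$ has property (T), then $\sum_g(1-g)E$, summed over a finite generating set, is the whole orthogonal complement of $E^\Gamma$. In that case $\bH_d(\Gamma;E)$ equals $H_d(\Gamma;E)$ for $d\ge1$ and is zero for $d\le0$.

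\begin{lemma}[Descent]\label{descent}
Let $Q_0\leftarrow Q_1\leftarrow\cdots$ be a complex of such complexes. Suppose the total complex is exact in degrees $\le d$, and its bottom row is exact in degree $d+1$. If $\bH_{d+1-p}(\Gamma;Q_p)=0$ for all $p\ge2$, then $\bH_d(\Gamma;Q_1)\to\bH_d(\Gamma;Q_0)$ is onto.
\end{lemma}

\begin{proof}
By \eqref{les} the total complex has $\bH_d=0$. Now filter it by $p$.
\end{proof}

\section{Angles between fixed spaces}\label{sec:angles}

In \cite{KKN21} it is proved that, for $m\ge7$, the Kazhdan constant of $\mathrm{SAut}(F_m)$ with respect to the Nielsen transvections is at least a constant multiple of $m^{-1/2}$. Hence there is an absolute constant $\kappa$ such that, for $|Y|=m\ge 7$ and any vector $v$ in a unitary representation of $G_Y$,
\begin{equation}\label{kkn}
\|v-p_{G_Y}v\|\le\kappa\sqrt m\,\max_g\|gv-v\|,
\end{equation}
where $g$ runs over the transvections and the inversions of letters.

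Let $\Lambda_Y$ denote $G_Y$, $\Gamma^r_Y$ or $A_Y(B)$. It is generated by $G_Y$ and subgroups $T_y$, $y\in Y$, with $T_y$ commuting with $G_{Y-y}$. Namely, $T_y$ is trivial, $\langle y\rangle^r$, or $\{t_y^a\mid a\in F_B\}$, respectively.

\begin{proposition}[Near orthogonality]\label{near}
There is an integer $c_0$, independent of $r$ and $B$, such that for $|Y|\ge c_0$ the group $\Lambda_Y$ has property (T) and the following holds with $\eps=c_0/|Y|$. For any unitary representation $E$, distinct $y,z\in Y$, and vectors $u\in E^{\Lambda_{Y-y}}$ and $u'\in E^{\Lambda_{Y-z}}$,
\begin{equation}\label{N}
|\ip u{u'}-\ip{p_{\Lambda_Y}u}{p_{\Lambda_Y}u'}|\le\eps\|u\|\|u'\|.
\end{equation}
\end{proposition}

We will bootstrap from $G_Y$ to the other groups, using inequalities of the form $R^2\ge\lambda R$ as in \cite{Oza16}. Such an inequality says that the positive operator $R$ has no spectrum in $(0,\lambda)$.

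\begin{lemma}[Spectral gaps]\label{gaps}
Suppose \eqref{N} holds for $\Lambda_Y$ with some $\eps$. Put $V=E^{\Lambda_Y}$ and $p=p_{\Lambda_Y}$.
\begin{enumerate}
\item Let $t_y$, $y\in Y$, be unitary operators that are permuted by the permutations of $Y$. Assume $t_y^{\pm1}V\subseteq E^{\Lambda_{Y-y}}$ and $pt_yt_zp=pt_yp$ for $y\neq z$. Then $R=p(1-\RE t_y)p$ satisfies $R^2\ge(1-2\eps)R$. If $pt_yp$ is self-adjoint, then also $R\le1+2\eps$.
\item Let $0\le\delta,\delta'\le2$ be commuting operators with $\delta V\subseteq E^{\Lambda_{Y-y}}$ and $\delta'V\subseteq E^{\Lambda_{Y-z}}$, where $y\ne z$. Then $R=p\delta p$ and $R'=p\delta'p$ satisfy $RR'+R'R\ge-2\eps(R+R')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in V$. For (1) put $X=p(1-t_y)p$. The vectors $(1-t_z)v$ and $(1-t_y^{-1})v$ both have squared norm $2\ip{Rv}v$, and their inner product is $\ip{(1-t_y)(1-t_z)v}v=\ip{Xv}v$. By \eqref{N},
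$$|\ip{Xv}v-\ip{Xv}{X^*v}|\le2\eps\ip{Rv}v.$$
Since $\RE\ip{Xv}{X^*v}\le\|Rv\|^2$, with equality when $X=X^*$, both claims follow. For (2), we have $\ip{\delta v}{\delta'v}\ge0$ and $\|\delta v\|^2\le2\ip{Rv}v$, and likewise for $\delta'$. So \eqref{N} gives $\RE\ip{Rv}{R'v}\ge-\eps\ip{(R+R')v}v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{near}]
Put $m=|Y|$, and let $e_y$ be the projection onto $E^{T_y}$. We first show that \eqref{N}, with $\eps=O(1/m)$, follows from an estimate
\begin{equation}\label{star}
\dist(v,E^{\Lambda_Y})=O(\|v-e_yv\|)\qquad\text{for }v\in E^{G_Y},
\end{equation}
with absolute implied constants. We may assume $u,u'$ are unit vectors orthogonal to $E^{\Lambda_Y}$. Split $Y$ into nearly equal halves $Y_1\ni y$ and $Y_2\ni z$. Let $\bar u$ be the average of the vectors $(y\,w)u$ over $w\in Y_1$, and define $\bar u'$ similarly using $z$ and $Y_2$. Then $\ip{\bar u}{\bar u'}=\ip u{u'}$. A transvection, an inversion or an element of $T_y$ fixes all but at most two terms of $\bar u$, so it moves $\bar u$ by $O(1/m)$. By \eqref{kkn} and \eqref{star} we get $\|\bar u\|=O(m^{-1/2})$, and similarly for $\bar u'$. This proves \eqref{N}.

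For $G_Y$ the estimate \eqref{star} is trivial. So we may now use Lemma~\ref{gaps} for $G_Y$, with $p=p_{G_Y}$ and with $m$ large enough that $\eps\le1/24$.

\noindent\textbf{The groups $\Gamma^r_Y$:} For $r=1$ apply Lemma~\ref{gaps}(1) to $t_y=y\in F_Y$, noting that $yz$ is primitive. We get $\dist(v,E^{\Gamma_Y^1})\le\|yv-v\|$ for $v\in E^{G_Y}$, which gives (T) and \eqref{star}. In general, the projections onto the fixed spaces of the $r$ normal factors commute with each other and with $\Gamma_Y^r$. Decompose $E$ by these projections. On each summand where some factor has no fixed vectors, use the case $r=1$ for that factor. This gives (T), and \eqref{star} with a constant independent of $r$.

\noindent\textbf{The groups $A_Y(B)$:} Let $v\in E^{G_Y}$. Let $e$ be any orthogonal projection that commutes with $t_y^a$ and $t_z^a$ and satisfies $(1-t_y^a)(1-t_z^a)(1-e)=0$. By \eqref{conj},
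\begin{equation}\label{two}
\RE\ip{(1-t_y^a)v}v=\RE\ip{(1-t_y^a)(1-t_z^a)v}v\le4\|ev\|^2.
\end{equation}
Take $e=(1-e_y)(1-e_z)$ and put $R_B=p(1-e_y)p$. Since $e_yv$ lies in the closed convex hull of the $t_y^av$, we get from \eqref{two} and \eqref{N} that
$$\ip{R_Bv}v\le4\ip{(1-e_y)v}{(1-e_z)v}\le4\|R_Bv\|^2+4\eps\ip{R_Bv}v.$$
So $R_B^2\ge(\frac14-\eps)R_B$, which proves \eqref{star}.

For (T) we induct on $|B|$. Let $B=B'+a$, and let $R_a=p(1-\RE t_z^a)p$. By Lemma~\ref{gaps}, the operator $R=R_{B'}+R_a$ satisfies $R^2\ge(\frac14-3\eps)R$. Its kernel in $E^{G_Y}$ is $E^{A_Y(B)}$. An almost invariant unit vector is close to some $v\in E^{G_Y}$. Then $\ip{R_av}v$ is small, and so is $\ip{R_{B'}v}v$ by induction. Hence $v$ is close to $\ker R$.
\end{proof}

We fix $c_0$ from now on, and set
$$L=120c_0,\qquad c=10L,\qquad C=100L^2.$$

\noindent\textbf{Exactness from angles:} The next two lemmas are instances of Garland's method \cite{Gar73}, in the form developed in \cite{DJ02,Kas11}. A direct sum over subsets $I$ is always graded by $|I|$ and carries the usual simplicial signs.

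\begin{lemma}[Exact rows]\label{rows}
Let $U_I$, for $I\subseteq T$, be closed subspaces of a Hilbert space, with projections $p_I$. Assume $\partial u=\sum_{i\in I}\pm p_{I-i}u$ makes $\bigoplus_IU_I$ a complex. Suppose that whenever $|I|=|I'|=k$, $|I\cap I'|=k-1$, $u\in U_I$ and $u'\in U_{I'}$, we have
$$|\ip{p_{I\cap I'}u}{p_{I\cap I'}u'}-\ip{p_{I\cup I'}u}{p_{I\cup I'}u'}|\le\eta\|u\|\|u'\|,$$
and that for all $u\in U_I$ with $|I|=k$,
$$\sum_{i\in I}\|p_{I-i}u\|^2+\sum_{i\notin I}\|p_{I+i}u\|^2\ge D\|u\|^2.$$
If $D>k(|T|-k)\eta$, then the complex is exact in degree $k$.

In particular, for a unitary representation $E$ of $\Gamma^r_T$, the complex $\bigoplus_IE^{\Gamma^r_{T\setminus I}}$ is exact in degree $k$ when $|T|\ge2c_0(k+1)$.
\end{lemma}

\begin{proof}
Expand $\|\partial u\|^2+\|\partial^*u\|^2$ for a chain $u$ of degree $k$. The two cross terms coming from a pair $I,I'$ have opposite signs, and each $I$ has $k(|T|-k)$ neighbors $I'$. So the Laplacian is at least $D-k(|T|-k)\eta>0$, which implies exactness. For the last claim take $D=|T|-k$ and $\eta=c_0/(|T|-k+1)$, using Proposition~\ref{near}.
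\end{proof}

Let $U,U'$ be closed subspaces, and let $p,q,q'$ be the projections onto $U\cap U'$, $U^\perp$ and $U'^\perp$. The \emph{cosine} of $U$ and $U'$ is the least $\eps$ such that $|\ip u{u'}-\ip{pu}{pu'}|\le\eps\|u\|\|u'\|$ for all $u\in U$ and $u'\in U'$. Recall that $U^\perp$ and $U'^\perp$ have the same cosine, and that it is at most $\eps$ if and only if $q+q'\ge(1-\eps)(1-p)$.

\begin{lemma}[Distributivity]\label{distr}
Let $U_1,\dots,U_k$ be closed subspaces with pairwise cosines at most $\eps\le1/(10k)$. Let $q_i$ be the projection onto $U_i^\perp$, and put $U_J=\bigcap_{i\in J}U_i$.
\begin{enumerate}
\item The operator $\sum_iq_i$ is at least $9/10$ on the complement of $\bigcap_iU_i$. In particular $\sum_iU_i^\perp$ is closed.
\item For distinct $a,b\notin J$, the cosine of $U_{J+a}$ and $U_{J+b}$ is at most $2\eps$.
\item The $U_i$ generate a distributive lattice of vector subspaces.
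\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q=\sum q_i$ and $w_i=\|q_ix\|$. Since $\RE\ip{q_ix}{q_lx}\ge-\eps w_iw_l$, we have
$$\|Qx\|^2\ge(1+\eps)\sum w_i^2-\eps\Big(\sum w_i\Big)^2.$$
This gives $Q^2\ge(1-k\eps)Q$, hence (1). For (2) we may assume $J+a+b$ is the whole index set. Let $v\in U_J$ be orthogonal to $U_{J+a+b}$, and write $v=Qx$ using (1). Minimizing the displayed bound over the $w_i$ with $i\in J$ gives $\|v\|^2\ge(1-2\eps)(w_a^2+w_b^2)$. Also $\|v\|^2=\ip v{q_ax+q_bx}\le\|q_av\|w_a+\|q_bv\|w_b$. Therefore
$$\dist(v,U_{J+a})^2+\dist(v,U_{J+b})^2\ge\|q_av\|^2+\|q_bv\|^2\ge(1-2\eps)\|v\|^2,$$
which is (2). Now Lemma~\ref{rows}, with $\eta=2\eps$ and $D$ equal to the degree, shows that $\bigoplus_JU_J$ is exact in positive degrees. The same holds for every subfamily, and this is equivalent to distributivity \cite[Chapter~1, Proposition~7.2]{PP05}.
\end{proof}

\noindent\textbf{Subspaces attached to spheres:} Let $S,Y,Z$ be disjoint, with $|Y|\ge L$, and let $E$ be a unitary representation of $G_{S\cup Y\cup Z}$. Put
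$$V=E^{A_Y(S\cup Z)},\qquad V^{\ell_x}=E^{A_{Y+x}((S-x)\cup Z)}\subseteq V\quad(x\in S).$$
The stabilizer of $\ell_x$ in $G_S$ normalizes the second group. So $V^{g\ell_x}=gV^{\ell_x}$ defines a subspace $V^\ell$ for every nonseparating sphere $\ell$ in $M_S$. Let $V_\ell$ be its orthogonal complement in $V$, and for a system $I$ of nonseparating spheres put $V_I=\bigcap_{\ell\in I}V_\ell$. In particular $V_\emptyset=V$. A \emph{pair of pants} is a copy of $M_{0,3}$ in the interior of $M_S$ with connected complement.

\begin{lemma}[Angles between spheres]\label{spheres}
If $\ell$ and $\ell'$ are disjoint and nonseparating, then the cosine of $V^\ell$ and $V^{\ell'}$ is at most $6c_0/|Y|$. If $\ell_0,\ell_1,\ell_2$ bound a pair of pants, then $V_{\ell_1}\subseteq V_{\ell_0}+V_{\ell_2}$.
\end{lemma}

\begin{proof}
Let $t_y$ be $x\mapsto xy$. The group $A_{Y+x}((S-x)\cup Z)$ is generated by $A_Y(S\cup Z)$ and $t_y$, so $V^{\ell_x}=\{v\in V\mid t_yv=v\}$. We may equally use $x\mapsto yx$, which is conjugate to $t_y$ in $A_Y(S\cup Z)$.

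The $t_y$ satisfy the hypotheses of Lemma~\ref{gaps}(1) for $\Lambda_Y=A_Y(S\cup Z)$, with $\eps=c_0/|Y|$. Indeed $t_y^{\pm1}$ conjugates $\Lambda_{Y-y}$ into $\Lambda_Y$, and both $t_yt_z$ and $t_y^{-1}$ are conjugate to $t_y$ by elements of $G_Y$. Conjugating by $G_S$, we get for each $\ell$ an operator $R_\ell$ on $V$ with kernel $V^\ell$, such that $R_\ell^2\ge(1-2\eps)R_\ell$ and $R_\ell\le1+2\eps$.

Up to the action of $G_S$ there are two kinds of pairs $\ell,\ell'$. If the pair is coconnected, it is $\ell_x,\ell_{x'}$, and we use the commuting automorphisms $x\mapsto xy$ and $x'\mapsto x'z$. Otherwise it is $\ell_x,g\ell_x$, where $g(b)=xbx^{-1}$ for $b$ in some non-empty $B\subseteq S-x$. Then we use $x\mapsto yx$ and the $g$-conjugate of $x\mapsto xz$. The latter is $x\mapsto xz$, $b\mapsto z^{-1}bz$, so again the two commute. Lemma~\ref{gaps}(2) now gives $(R_\ell+R_{\ell'})^2\ge(1-4\eps)(R_\ell+R_{\ell'})$. So the projections onto $V_\ell$ and $V_{\ell'}$ have sum at least $(1-4\eps)/(1+2\eps)\ge1-6\eps$ on the complement of $V^\ell\cap V^{\ell'}$.

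Every pair of pants is equivalent to the one bounded by $\ell_x$, $\ell_{x'}$ and $g\ell_{x'}$, where $g$ is $x\mapsto x'^{-1}x$. The $g$-conjugate of $x'\mapsto yx'$ is the product of $x\mapsto yx$ and $x'\mapsto yx'$. A vector fixed by two of these three automorphisms is fixed by the third. Now take orthogonal complements.
\end{proof}

Put $k(Y)=\lfloor2|Y|/L\rfloor\ge2$. By Lemma~\ref{spheres}, Lemma~\ref{distr} applies to the $V_\ell$, and also to the $V^\ell$, for any $k(Y)$ disjoint nonseparating spheres.

\begin{definition}[Sphere complex]
Let $R(S,Y)=\bigoplus_IV_I$, where $I$ runs over the coconnected systems in $M_S$ with $0\le|I|\le k(Y)$. The differential is the alternating sum of the inclusions $V_I\subseteq V_{I-\ell}$. We suppress $E$ and $Z$ from the notation.
\end{definition}

By (S1), the term of degree $i$ is induced from a unitary representation of a finite extension of $F_{|S|-i}^{2i}\rtimes\Aut(F_{|S|-i})$. This determines its bottom row.

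\section{Homological stability}\label{sec:stab}

In the next section we prove that $\bH_d(G_S;R(S,Y))$ vanishes when $Y$ is large compared to $S$ and $S$ is large compared to $d$. Here we derive our main results from this. To make the induction run we need a class of coefficients that are not unitary. They are similar in spirit to the polynomial coefficients of \cite{vdK80}, and their use parallels that of affine groups in \cite{Cha84}.

\subsection{Slot complexes}

Let $F$ be a free group and $E$ an $F$-module. Write $D_FE$ for the tensor product over $F$ of the augmentation ideal with $E$, and write $[w]=w-1$. Then $D_FE$ is the direct sum of the spaces $[x]\otimes E$ over a basis of $F$, and
$$[ww']\otimes e=[w]\otimes w'e+[w']\otimes e,\qquad\partial([w]\otimes e)=(w-1)e.$$
The complex $[D_FE\to E]$ computes $H_*(F;E)$.

\noindent\textbf{Standard modules:} Let $E$ be a unitary representation of $\Gamma^r_S$. Applying $D_{F_S}$ for each of the $r$ factors gives a $G_S$-module $M$, which we call \emph{standard}. Its bottom row is the space of vectors in $E^{G_S}$ that are orthogonal to the fixed space of each factor, and the map to it is $p_{G_S}\partial_1\cdots\partial_r$. This map has dense image, so identities between bounded maps of bottom rows can be checked on the modules.

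For $B\subseteq S$ we have $D_{F_S}E=D_{F_B}E\oplus\bigoplus_{y\in S\setminus B}[y]\otimes E$. So $M$ is a direct sum of standard $G_B$-modules, and we write $U_B(M)$ for the sum of their bottom rows. For $B\subseteq B'$ there is a map $U_B(M)\to U_{B'}(M)$ compatible with the maps from $M$. It applies $y-1$ in each factor carrying a symbol $[y]$ with $y\in B'\setminus B$, and then applies $p_{G_{B'}}$. These spaces and maps are permuted by $W_S$.

\begin{lemma}[Rows of standard modules]\label{stdrows}
The complex $\bigoplus_{J\subseteq S}U_{S\setminus J}(M)$ is exact in degree $k$ if $|S|\ge r+2c_0(k+r+1)$.
\end{lemma}

\begin{proof}
Filter by the number of factors carrying a symbol $[y]$ with $y\in J$. In the associated graded these symbols are fixed. Removing their letters from $S$, we are left with shifted copies of complexes $\bigoplus_{J\subseteq T}U(T\setminus J)$ with $|T|\ge|S|-r$. Here $U(B)$ consists of the vectors in $E^{G_B}$ orthogonal to the fixed spaces of $F_B$ in some fixed set of $r'\le r$ factors. The projections onto these fixed spaces commute. So there is an exact sequence of orthogonal projections, natural in $B$,
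$$0\to U(B)\to E^{G_B}\to\bigoplus E^{\Gamma^1_B}\to\bigoplus E^{\Gamma^2_B}\to\cdots\to E^{\Gamma^{r'}_B}\to0.$$
Apply Lemma~\ref{rows} to the terms after $U(B)$, in degrees at most $k+r$.
\end{proof}

\begin{definition}[Slots]
Let $E$ be a unitary representation of
$$\big(A_{X_1}(S)\times\cdots\times A_{X_b}(S)\times F_S^r\big)\rtimes G_S,$$
where each $|X_i|\ge L$. Let $B\subseteq S$. Fix a finitely generated free group $\Phi_i$ mapping onto $G_{X_i}$, with trivial $G_S$-action. Then $F_B*\Phi_i$ maps onto $A_{X_i}(B)$, with $F_B$ acting through one letter of $X_i$. Let $q_i(B)$ be the projection onto the complement of $E^{A_{X_i}(B)}$. The \emph{slot complex} $K(B)=K(B;E)$ is obtained from $E$ by applying the following commuting operations.
\begin{itemize}
\item For each of the first $b$ factors, a \emph{closed slot} $E\mapsto[D_{F_B*\Phi_i}E\to q_i(B)E]$, in degrees $1$ and $0$.
\item For each of the last $r$ factors, an \emph{open slot} $E\mapsto D_{F_B}E$, in degree $1$.
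\end{itemize}
It has $s=b+r$ slots and \emph{weight} $w=2b+r$. We say $\bH_{e+s}(G_B;K(B))$ has \emph{level} $e$.
\end{definition}

The terms of $K(B)$ are sums of standard $G_B$-modules, which gives its bottom row. By property (T) the map in a closed slot is onto, and it has a linear section commuting with the other slots. The same holds on bottom rows. So $K(B)$ and its bottom row are both exact in degrees $<s$, and by \eqref{les} all groups of level $e\le-2$ vanish.

\begin{theorem}[Vanishing for slot complexes]\label{slots}
Put $N(e,w)=C(e+2)+cw$. If $K(S)$ has $s$ slots and weight $w$, and $|S|\ge N(e,w)$, then $\bH_{e+s}(G_S;K(S))=0$.
\end{theorem}

We induct on $e\ge-1$, and for fixed $e$ on $w$. From now on fix $(e,w)$, put $d=e+s$, and assume the theorem for all earlier pairs.

\begin{lemma}[Restriction]\label{restrict}
For $B\subseteq S$, the complex of $G_B$-modules $K(S)/K(B)$ has a finite filtration whose quotients are homotopy equivalent to complexes $K'(B)[t]$. Here $t\ge1$, and $K'$ is a slot complex with $s-t$ slots and smaller weight.
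\end{lemma}

\begin{proof}
Filter each slot by the corresponding slot for $B$. For an open slot the quotient is $E^{\oplus(S\setminus B)}$ in degree one. For a closed slot it is a surjection
$$E^{\oplus(S\setminus B)}\to(q_i(S)-q_i(B))E$$
that commutes with $G_B$ and with the other factors. This splits, so it is equivalent to its kernel in degree one. In both cases we get a unitary representation for the remaining slots.
\end{proof}

\begin{lemma}[Stability]\label{stab}
If $|S|>N(e,w)-2L$ and $y\in S$, then the map
$$\bH_d(G_{S-y};K(S-y))\to\bH_d(G_S;K(S))$$
is onto.
\end{lemma}

\begin{proof}
Let $Q_p$ be the tensor product of $K(S)$ with the chains on systems of $p$ handles in $M_S$. It is induced from $G_{S\setminus J}\times W_J$, where $|J|=p$. The total complex is exact in degrees $\le d$ by (S3). Its bottom row is built from the $W_S$-coinvariants of the complexes in Lemma~\ref{stdrows}, so it is exact in degree $d+1$.

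By Lemma~\ref{restrict}, $\bH_{d+1-p}(G_{S\setminus J};K(S))$ is built from groups of level $e+1-p$ and weight at most $w$. For $p\ge2$ these vanish, since $|S|-p\ge N(e+1-p,w)$. So by Lemma~\ref{descent} every class comes from $\bH_d(G_{S-y};K(S))$. Finally $\bH_d(G_{S-y};K(S)/K(S-y))=0$, since it is built from groups of level $e$ and smaller weight.
\end{proof}

\noindent\textbf{Adding a slot:} Let $B\subseteq S$. Suppose $G_B$ acts on a free group $F$, and the inclusion of $G_B$ extends to a homomorphism $F\rtimes G_B\to G_S$. Let $K'\subseteq K(S)$ be a subcomplex preserved by this group. Then
$$H_*(F\rtimes G_B;K')=H_*(G_B;[D_FK'\to K']).$$
So $\bH_*(G_B;K')\to\bH_*(G_S;K(S))$ factors through $\bH_*(G_B;[D_FK'\to K'])$. On bottom rows the second map is zero on $U(D_FK')$; this is a chain map by density. The same applies to a product of two free groups.

In particular, let $Y\subseteq S\setminus B$ with $|Y|\ge L$. The subgroup $A_Y(B)\le G_S$ commutes with all the slots of $K(B)$. If $E_1$ is the orthogonal complement of its fixed space, then
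\begin{equation}\label{kill}
\begin{gathered}
\bH_d(G_B;K(B;E_1))\to\bH_d(G_S;K(S))\\
\text{factors through a group of level }e-1\text{ and weight }w+2.
\end{gathered}
\end{equation}

\subsection{Positive weight}

\begin{proof}[Proof of Theorem~\ref{slots} for $w>0$]
Choose $B\subseteq S$ with $S\setminus B=Y=Y_1\sqcup Y_2$ and $|Y_i|=L$. By Lemma~\ref{stab} every class comes from $\bH_d(G_B;K(B))$. Note that $|B|\ge N(e,w-1)$ and $|B|\ge N(e-1,w+2)$.

\noindent\textbf{Case 1: There is an open slot.} By \eqref{kill} we only need to consider $K(B;E_0)$, where $E_0=E^{A_Y(B)}$. Write it as $D_{F_B}K'[1]$, where $K'$ is formed from the other slots. Pick $y\in Y$, and consider the subcomplex
$$\widetilde K=\big(D_{F_B}K'\oplus[y]\otimes K'\big)[1]\subseteq K(S).$$
The group $F=\{t_y^a\mid a\in F_B\}$ preserves $\widetilde K$. It acts trivially on the first summand, and
$$t_y^a([y]\otimes v)=[ya]\otimes v=[y]\otimes av+[a]\otimes v.$$
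So the differential $D_F\widetilde K\to\widetilde K$ vanishes on $D_FD_{F_B}K'[1]$. The quotient of $D_F\widetilde K$ by this subcomplex is $D_{F_B}K'[1]$, and it maps to $\widetilde K$ by $u\mapsto(u,[y]\otimes\partial u)$. This map is split injective, with cokernel $K'[1]$. Give $D_F\widetilde K$ the bottom row of that quotient; the subcomplex has bottom row zero, since $F$ acts trivially on it.

We conclude that $\bH_d(G_B;[D_F\widetilde K\to\widetilde K])$ is built from a group of level $e-1$ and weight $w+1$, and a group of level $e$ and weight $w-1$. Both vanish, and our map factors through this group.

\noindent\textbf{Case 2: All slots are closed.} Let $K'$ be formed from all slots but the first. The quotient of $K(B)$ by $K'(B;q_1(B)E)$ is the sum of a slot complex in which the first slot is open and of copies of $K'(B;E)[1]$. These contribute groups of level $e$ and smaller weight, which vanish. So, with $E'=q_1(S)E$, the map
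$$\psi\colon\bH_d(G_B;K'(B;E'))\to\bH_d(G_S;K(S))$$
is onto. We must show that it is zero.

Consider the algebra of bounded operators on $E'$ that commute with $G_B$ and with the groups defining $K'(B)$. The operators $\Theta$ with $\psi\circ\Theta_*=0$ form a right ideal, which contains the following.
\begin{itemize}
\item $1-g$ for $g\in G_Y$, since $g$ commutes with $G_B$ and inner automorphisms act trivially on homology.
\item $1-g$ for $g\in A_{X_1}(Y)$. Lifting $g$ to $F_Y*\Phi_1$, the map $v\mapsto[g]\otimes v$ is a $G_B$-equivariant nullhomotopy, up to sign.
\item $q'q''$, where $q'$ and $q''$ project onto the complements of the fixed spaces of $A_{Y_1}(B)$ and $A_{Y_2}(B)$. Indeed on $q'q''E'$ we can add two closed slots to $K'$, which leads to a group of level $e-1$ and weight $w+2$.
\end{itemize}
So the ideal contains $\Theta=q'q''+\sum_g(1-g)(1-g)^*$, where $g$ runs over finite generating sets of $G_Y$ and $A_{X_1}(Y)$. It suffices to show that $\Theta$ is invertible.

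If not, there are unit vectors $v\in E'$ with $\ip{\Theta v}v$ arbitrarily small. By (T) we may take them to be fixed by $G_Y$. By \eqref{two}, with $e=q'q''$, they are almost fixed by $t_y^a$ for $y\in Y_1$ and $a\in B$. They are also almost fixed by the generators of $A_{X_1}(Y)$. For $x\in X_1$, conjugation by $t_y^a$ takes $t_x^y$ to $t_x^{ya}=t_x^yt_x^a$. Hence these vectors are almost invariant under $A_{X_1}(S)$. But this group has (T) and fixes no non-zero vector in $E'$, a contradiction.
\end{proof}

\subsection{Weight zero}

A slot complex of weight zero is just a unitary representation of $G_S$. Levels $e\le0$ follow from (T), so let $e=j\ge1$. We are assuming Theorem~\ref{slots} at all levels below $j$.

\begin{lemma}[Marked points]\label{marked}
Let $E$ be a unitary representation of $\Gamma^r_S$. If $1\le q\le j$ and $|S|\ge N(q-1,1)$, then $H_q(G_S;E)\to H_q(\Gamma_S^r;E)$ is onto. If $q<j$ and $|S|\ge N(q,0)$, then $\bH_q(\Gamma^r_S;E)=0$.
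\end{lemma}

\begin{proof}
Apply $E\mapsto[D_{F_S}E\to E]$ for each factor. The resulting complex of $G_S$-modules computes $H_*(\Gamma_S^r;E)$, and its bottom row is exact in positive degrees. Its term of degree $s$ is a sum of slot complexes with $s$ open slots. For $s\ge1$ these contribute groups of level $q-s$ and weight $s$, which vanish. This proves the first claim. The second follows from the first and the induction hypothesis, or from (T) if $q\le0$.
\end{proof}

\begin{proposition}[Vanishing for sphere complexes]\label{telescope}
Let $d\le j$. If $|Y|\ge L$, $|S|\ge L(d+1)$ and $|S|+|Y|\ge N(d,0)$, then $\bH_d(G_S;R(S,Y))=0$.
\end{proposition}

\begin{proof}
For $d\le0$ this follows from (T). We induct on $d$, and then on $|S|$, for all $Y$, $Z$ and $E$ at once. Put $k=k(Y)$. If $k\ge3|S|$, the claim is Theorem~\ref{acyclic}. Otherwise $|Y|<3L|S|/2$, and so $|S|\ge50L(d+2)$.

\noindent\textbf{Removing a handle:} Let $Q_p$ be the sum, over all systems of $p$ handles in $M_S$, of the subcomplex of $R(S,Y)$ spanned by the systems lying beyond the enveloping sphere. It is induced from $R(S\setminus J,Y)$, where $|J|=p$ and $J$ has been moved into $Z$. For a fixed system $I$, the complex in the $p$-direction is $V_I$ tensored with the chains on handle systems in $M_S\setminus I$. So the total complex is exact in degrees $\le d$ by (S3). Its bottom row is exact in degree $d+1$, by Lemma~\ref{rows} for the groups $\St_I$. The terms with $p\ge2$ satisfy the hypothesis of Lemma~\ref{descent}, by induction on $d$. Hence, with $S'=S-y$, the map
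$$\bH_d(G_{S'};R(S',Y))\to\bH_d(G_S;R(S,Y))$$
is onto.

\noindent\textbf{Discarding the top terms:} Consider a term of degree $i\ge k$ in $R(S',Y)$ or $R(S',Y+y)$. Its contribution in total degree at most $d+1$ is a quotient of a group $\bH_q(F_{|S'|-i}^{2i}\rtimes\Aut(F_{|S'|-i});-)$ with $q\le d+1-i<j$. Since $|Y|<L(i+1)/2$ and $i\ge2$, we have
$$|S'|-i\ \ge\ N(d,0)-|Y|-1-i\ \ge\ N(d,0)-C(i-1)\ \ge\ N(q,0).$$
So these contributions vanish by Lemma~\ref{marked}. We may therefore truncate both complexes to degrees $<k$ without changing $\bH_d$.

\noindent\textbf{Moving $y$ into $Y$:} The degree zero term of $R(S',Y+y)$ is $V^{\ell_y}$, and the subspace of it attached to a sphere $\ell$ is $V^{\ell_y}\cap V^\ell$. Let $|I|<k$. By distributivity for the system $I+\ell_y$, the orthogonal projection $V\to V^{\ell_y}$ maps $V_I$ onto the corresponding term of $R(S',Y+y)$, with kernel $V_{I+\ell_y}$. We get an exact sequence
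$$0\to\bigoplus_{|I|<k}V_{I+\ell_y}\to R(S',Y)_{<k}\to R(S',Y+y)_{<k}\to0,$$
in which each degree is induced from a split sequence of unitary representations. The right-hand complex has $\bH_d=0$ by induction on $|S|$. The inclusion of the left-hand complex into $R(S,Y)$ is $G_{S'}$-equivariantly nullhomotopic, by coning with $\ell_y$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slots} for $w=0$]
Let $E$ be a unitary representation of $G_T$ with $|T|\ge N(j,0)$. Write $T=S\sqcup Y$ with $|Y|=L$, and take $Z=\emptyset$. By Lemma~\ref{stab} and \eqref{kill}, the map $H_j(G_S;V)\to H_j(G_T;E)$ is onto.

We have $\bH_j(G_S;R(S,Y))=0$ by Proposition~\ref{telescope}. The terms of degree $i\ge2$ contribute nothing in total degree $j+1$, by Lemma~\ref{marked}. So $H_j(G_S;V)$ is the image of $H_j(\St_{\{x\}};V_{\ell_x})$, for $x\in S$. By Lemma~\ref{marked} again, it is the image of $H_j(G_{S-x};V_{\ell_x})$. But $V_{\ell_x}$ is orthogonal to the fixed space of $A_{Y+x}(S-x)$. So by \eqref{kill} this last group maps to zero in $H_j(G_T;E)$.
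\end{proof}

This completes the induction, and our main results follow.

\begin{proof}[Proof of Theorem~\ref{main}]
Take $C_0=3C$. For $F_n^r\rtimes\Aut(F_n)$, with $r\ge0$, the statement about homology is Theorem~\ref{slots} together with Lemma~\ref{marked}. These groups are of type $FP_\infty$. So their homology and cohomology are computed by a complex of Hilbert spaces with bounded differentials and by its adjoint. The complex is exact in degrees $1,\dots,j$, and its first differential has closed range by (T). Hence the adjoint complex is exact in the same degrees.

For a complex representation of $\Out(F_n)$ with $n\ge2$, the cohomology of $\Out(F_n)$ is a direct summand of that of $\Aut(F_n)$ \cite[Theorem~7.1]{Kaw05}. So it vanishes too, and taking adjoints again gives the homology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{twisted}]
Let $F_n^s$ act trivially on $E$. The complex with $s$ open slots is then $(H^{\otimes s}\otimes E)[s]$, with bottom row zero. Apply Theorem~\ref{slots}, noting that $N(j,s)\le3C(j+s)$.
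\end{proof}

\section{Connectivity}\label{sec:conn}

It remains to prove the result that started the induction in Proposition~\ref{telescope}. Nothing from Section~\ref{sec:stab} is used here.

\begin{theorem}[Acyclicity Theorem]\label{acyclic}
If $d\ge1$, $|S|\ge L(d+1)$ and $k(Y)\ge3|S|$, then $\bH_d(G_S;R(S,Y))=0$.
\end{theorem}

Put $m=|S|$ and $M=M_S$. The space $\bigcap_{x\in S}V^{\ell_x}$ is fixed by $G_S$, so it lies in every $V^\ell$. It therefore splits off from $R(S,Y)$ in degree zero. It contributes nothing, because $H_d(G_S;\Q)=0$ for $m\ge2d+2$ \cite{Gal11}. We replace $V$ by the orthogonal complement of this space.

A system in $M$ has fewer than $3m$ spheres. So the truncation in $R(S,Y)$ is vacuous, and Lemmas~\ref{distr} and~\ref{spheres} give the following.
\begin{itemize}
\item[(D)] For any system of nonseparating spheres, the $V_\ell$ generate a distributive lattice.
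\item[(P)] If $\ell_0,\ell_1,\ell_2$ bound a pair of pants, then $V_{\ell_1}\subseteq V_{\ell_0}+V_{\ell_2}$.
\item[(F)] For a coconnected system of $m$ spheres, $\sum V_\ell=V$.
\end{itemize}
By \eqref{les} it suffices to show that $R(S,Y)$ is exact in degrees $\le d$, and that its bottom row is exact in degree $d+1$. We use repeatedly that, for a distributive family of subspaces $X_i$ of $X$, the complex $\bigoplus_JX_J$ of their intersections is a resolution of $X/\sum X_i$.

\subsection{Connectivity of the pieces}

Let $N$ be a union of components of $M$ cut along a system, and let $g$ be the sum of their genera. In each component choose a base sphere that is nonseparating in $M$. Let $X$ be a vector space with a subspace $X_\ell$ for each sphere in $N$, including boundary spheres, that is nonseparating in $M$. Assume that (D) and (P) hold, and that $X_\ell=X$ for each base sphere $\ell$. Put $R(N;X)=\bigoplus_IX_I$, where $I$ runs over the systems in $N$ that are coconnected in each component.

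\begin{lemma}[Pieces]\label{pieces}
$R(N;X)$ is exact in degrees $<g/2$.
\end{lemma}

\begin{proof}
We induct on $g$, discarding components of genus zero whenever they occur. A handle system $J$ in $N$ means one in each component, possibly empty. Let $N_J$ be the part of $N$ beyond the enveloping spheres. Let $R_J\subseteq R(N;X)$ be spanned by those $I$ in which every sphere either is a sphere of $J$ or lies in $N_J$; call such $I$ \emph{compatible} with $J$. Then $R_\emptyset=R(N;X)$, and $R_J\subseteq R_{J'}$ for $J'\subseteq J$. So $\bigoplus_JR_J$ is a double complex.

\noindent\textbf{The total complex:} Fix $I$, and filter the complex of compatible $J$ by the number of handles whose spheres lie in $I$. Once these handles are fixed, the remaining ones form a handle system in a manifold of total genus $g-|I|$. By (S3) and the K\"unneth formula, this complex is exact in degrees $<(g-|I|)/2$. Hence the total complex is exact in degrees $<g/2$.

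\noindent\textbf{The complexes $R_J$:} Let $J\neq\emptyset$, and put $\bar X=X/\sum X_\ell$, the sum being over the spheres of $J$. By (D), summing first over the subsets of these spheres shows that $R_J$ is quasi-isomorphic to $R(N_J;\bar X)$. An enveloping sphere is obtained from the base sphere by tubing successively to both sides of each sphere of $J$. Each of these steps bounds a pair of pants, so by (P) the subspace of $\bar X$ attached to an enveloping sphere is all of $\bar X$. By induction, $R_J$ is exact in degrees $<(g-|J|)/2$.

Let $i<g/2$. For $|J|\ge2$ we have $i+1-|J|<(g-|J|)/2$. It follows that $H_i(R(N;X))$ is generated by the images of the $H_i(R_J)$ with $|J|=1$.

\noindent\textbf{A single handle:} Let $\ell$ be the sphere of such a $J$. Let $\ell'$ be obtained by tubing $\ell$ to the base sphere inside the enveloped region. These three spheres bound a pair of pants, so $X_\ell+X_{\ell'}=X$. Let $N'$ be the result of cutting $N$ along $\ell$ and $\ell'$ and removing the pants. It has total genus $g-1$, and we use $\ell$ as its new base sphere. Then $R_J$ lies in the subcomplex
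$$R^+=\bigoplus_{I\text{ in }N'}\big[X_{I+\ell}\oplus X_{I+\ell'}\to X_I\big]\subseteq R(N;X).$$
By (D), each bracket is a surjection with kernel $X_{I+\ell+\ell'}$. So $R^+$ is quasi-isomorphic to $R(N';X_\ell\cap X_{\ell'})[1]$, and $H_i(R^+)=0$ by induction. Hence $H_i(R_J)$ maps to zero.
\end{proof}

\subsection{Connectivity of the sphere complex}

The next proof adapts the argument by which \cite{Hat95} passes from all systems to coconnected ones.

\begin{proposition}[Exactness]\label{exact}
$R(S,Y)$ is exact in degrees $\le m/2$.
\end{proposition}

\begin{proof}
Let $R^{\mathrm{all}}=\bigoplus_IV_I$, where $I$ runs over all systems whose spheres are individually nonseparating. We claim that it is exact. Consider the double complex
$$\bigoplus_{\sigma_0<\cdots<\sigma_p}\ \bigoplus_{I\subseteq\sigma_0}V_I,$$
where the $\sigma_i$ are simple systems. For fixed $I$, (S2) shows that the $p$-direction is a resolution of $V_I$. So the total complex is quasi-isomorphic to $R^{\mathrm{all}}$. On the other hand, a simple system contains a coconnected system of $m$ spheres. So the $I$-direction is exact by (D) and (F), and the claim follows.

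Now filter $R^{\mathrm{all}}/R(S,Y)$ by the number of components of $M\setminus I$. Let $\mu\subseteq I$ consist of the spheres whose two sides lie in different components. In the associated graded, $\mu$ is constant, and the summand for $\mu$ is $R(M\setminus\mu;V_\mu)[|\mu|]$. Here $|\mu|\ge2$. Each component of $M\setminus\mu$ has a boundary sphere in $\mu$, and the total genus is at least $m-|\mu|+1$. By Lemma~\ref{pieces}, the summand is exact in degrees less than
$$|\mu|+(m-|\mu|+1)/2\ \ge\ (m+3)/2.$$
The long exact sequence finishes the proof.
\end{proof}

\subsection{Connectivity of the bottom row}

\begin{proof}[Proof of Theorem~\ref{acyclic}]
By Proposition~\ref{exact}, only the bottom row remains. For $I\subseteq S$ write $V_I$ for the subspace attached to $\{\ell_x\}_{x\in I}$, let $\pi_I$ be the projection onto it, and put $U_I=V_I^{\St_I}$. By (S1), the bottom row is the complex of $W_S$-coinvariants of $\bigoplus_IU_I$. We apply Lemma~\ref{rows} in degree $k=d+1$. Let $\eps=6c_0/|Y|$, so that $(k+1)\eps\le1/10$.

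For $u\in U_I$, the projection of $u$ to $U_{I-x}$ is $p_{\St_{I-x}}u$, and its projection to $U_{I+x'}$ is $\pi_{I+x'}u$. Consider the two inner products compared in Lemma~\ref{rows}, for unit vectors $u$ and $u'$. The first is within $c_0/(m-k+1)$ of $\ip u{u'}$, by Proposition~\ref{near} for $\St_{I\cap I'}$. The second is within $2\eps$ of $\ip u{u'}$, by Lemma~\ref{distr}(2). Since $m\ge Lk$, we may take $\eta$ with $k\eta<1/4$.

Now let $u\in U_I$ be a unit vector, and pick $x\in I$ and $x'\notin I$. The automorphism $g\colon x\mapsto x'^{-1}x$ lies in $\St_I$, so it fixes $u$. The spheres $\ell_x$, $\ell_{x'}$ and $g\ell_{x'}$ bound a pair of pants, so $u$ is orthogonal to $V^{\ell_{x'}}\cap V^{g\ell_{x'}}$. The projections of $u$ to $V_{\ell_{x'}}$ and $V_{g\ell_{x'}}$ have equal norm. By Lemma~\ref{spheres}, each has squared norm at least $(1-\eps)/2$. Lemma~\ref{distr}(1) then gives
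$$\|u-\pi_{I+x'}u\|^2\le\frac{10}9\cdot\frac{1+\eps}2<\frac23.$$
So we may take $D=(m-k)/3>k(m-k)\eta$, and the bottom row is exact in degree $k$.
\end{proof}

\begin{remark}[Concluding remarks]
Several questions remain. First, $C_0$ can be computed from the constant $\kappa$ in \eqref{kkn}, but the value obtained is very large. What is the optimal slope, and is it $1$, as for $\mathrm{SL}_n(\mathbb Z)$ in \cite{BS23}? Second, we have not treated the partially symmetric groups of \cite{Zar12} with distinguished generators. Do all of their finite index subgroups have the same rational homology as the pure group, up to taking invariants, in a linear range? Third, our use of angles is confined to characteristic zero. Is there any uniform control on the torsion in the low-dimensional homology of finite index subgroups of $\Aut(F_n)$?
\end{remark}

\end{document}
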